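\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Large solutions of NLS with point interactions]{Nonlinear Schr\"odinger equation with attractive point interactions in one dimension: relaxation of solutions of arbitrary size}
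\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the one-dimensional Schr\"odinger equation with the defocusing nonlinearity $|\psi|^{2\mu}\psi$ and a potential given by two Dirac masses or, more generally, by a compactly supported measure. Suppose that the linear Hamiltonian has one bound state and no zero resonance, and that $\mu$ is below a threshold depending only on the potential. We prove that every finite energy solution, without any restriction on its size or symmetry, converges uniformly in space to zero or to the orbit of a single ground state. For every $\mu>0$ we prove that all ground states of positive frequency are asymptotically stable. When the double well has two bound states and $\mu$ is small, we show that the beating between the wells is small in time average for all initial data.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

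A linear wave trapped in a potential well keeps its modal content forever. In a symmetric double well this leads to a periodic beating between the two wells. In Kerr media and in Bose--Einstein condensates the modes interact, and one expects the emission of radiation to drive the wave towards a stationary state. This expectation is a form of the soliton resolution conjecture. For double wells, the dynamics has mostly been described on long but finite time intervals \cite{BS,DMW,MW}.

A simple model in which to ask what happens at infinite time is
\begin{equation}\label{nls}
\left\{\begin{array}{l}
i\partial_t\psi_t=H\psi_t+\nu|\psi_t|^{2\mu}\psi_t,\\
\psi_t|_{t=0}=\psi_0\in H^1(\R),
\end{array}\right.\qquad H=-\frac{d^2}{dx^2}+V,\quad \mu,\nu>0,
\end{equation}
with $V=\alpha(\delta_a+\delta_{-a})$. Stationary states for this potential were studied by Jackson and Weinstein \cite{JW}. Kova\v r\'{\i}k and Sacchetti \cite{KS} raised the question of the time behaviour at a fixed distance between the wells. They computed the linear propagator and proved dispersive estimates and local well-posedness.

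In the presence of a bound state, the long time behaviour is understood mainly near a given solution. For one attractive $\delta$, small solutions were treated by Masaki, Murphy and Segata \cite{MMS1} and by Cuccagna and Maeda \cite{CM}. The latter obtain attraction to the set of ground states for all $\mu>0$, and selection of one ground state for $\mu>1/2$. In \cite{MMS2} ground states of any size are shown to be asymptotically stable for $\mu>2$, under weighted perturbations and a spectral hypothesis which is left as a conjecture.

For large data the limiting states have been identified in integrable cases, such as the cubic equation with one $\delta$ and even data \cite{DP,LL}, and in models with a nonlinearity concentrated at points \cite{KK}. For power nonlinearities, Tao \cite{T} found a compact attractor for radial solutions in dimension at least $11$. In one dimension and for $\mu>2$, Soffer and Stewart \cite{SS} split every solution into a free wave and a part concentrated in $|x|\le t^{1/2+}$. Neither result identifies the trapped part.

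Here we identify it when $\mu$ is small and $H$ has one bound state: every solution converges to one ground state or to zero, see Theorem \ref{global}. To our knowledge this is the first such result for data of arbitrary size, for a non-integrable Schr\"odinger equation with a power nonlinearity and a prescribed trapping potential. The proof has three steps. Exterior Morawetz estimates show that all limit trajectories are localised. A virial estimate around a complex multiple of the ground state, valid at any distance from it, shows that localised solutions are stationary. A local argument then shows that the frequency converges. The last step works for every $\mu>0$. It gives Theorem \ref{local} and the defocusing case of the conjecture of \cite{MMS2}. For two bound states we obtain the weaker Theorem \ref{beating}.

The reduction to a rigidity theorem follows the strategy of Martel and Merle \cite{MM}, and the use of virial estimates near a ground state follows \cite{KMM,CM}. Exterior versions of the Morawetz estimate and of the interaction Morawetz estimate \cite{CGT,PV} were proved for this equation in \cite{SS}. The defocusing term is used to absorb errors in \cite{T,SS}. We run these estimates along curves which return to a fixed distance from the wells.

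Section \ref{prelim} collects basic facts and section \ref{main-res} states the results. They are proved in section \ref{proofs}, except for two technical estimates which are proved in the appendices. We write $\|\cdot\|_p$ for the norm of $L^p(\R)$, $\|\cdot\|=\|\cdot\|_2$, and $(u,v)=\int u\bar v$.

\section{Preliminaries}\label{prelim}

Let $V$ be a real finite measure supported in $[-a,a]$, and let $H$ be the operator given by the form $\|\psi'\|^2+\int|\psi|^2dV$ on $H^1(\R)$. Its essential spectrum is $[0,\infty)$. We denote its negative eigenvalues by $E_1<E_2<\dots$ and the normalised real eigenfunctions by $\varphi_j$, with $\varphi_1>0$. We use two hypotheses.
\begin{itemize}
\item[(H1)] $H$ has exactly one negative eigenvalue.
\item[(H2)] The equation $Hw=0$ has no nonzero bounded solution.
\end{itemize}
Both hold for one attractive $\delta$. For $V=\alpha(\delta_a+\delta_{-a})$ with $\alpha<0$ we write $H=H_\alpha$. Then (H1) holds if $a|\alpha|\le1$. If $a|\alpha|>1$ there are exactly two eigenvalues, and $\varphi_2$ is odd, see \cite[Sec.~2]{KS}. Solutions of $H_\alpha w=0$ are piecewise linear. One checks that (H2) fails only for $a|\alpha|=1$, and that the bounded solution is then odd.

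Put $F(u)=\nu|u|^{2\mu}u$. The group $e^{-itH}$ acts continuously on $H^1$. On balls of $H^1$ the map $F$ is bounded in $H^1$ and Lipschitz in $L^2$. By the standard theory \cite{C,KS}, \eqref{nls} has a solution in $C(\R,H^1)\cap C^1(\R,H^{-1})$, unique in $L^\infty_{\rm loc}(\R,H^1)$. It conserves the $L^2$ norm and
\[
\cE[\psi]=\|\psi'\|^2+\int|\psi|^2dV+\frac{\nu}{1+\mu}\|\psi\|_{2+2\mu}^{2+2\mu}.
\]
Hence it is bounded in $H^1$ and uniformly continuous in $(t,x)$.

A ground state is a positive $H^1$ solution of
\begin{equation}\label{gs}
HQ+\omega Q+\nu Q^{1+2\mu}=0.
\end{equation}
Then $e^{i\omega t}Q$ solves \eqref{nls}. Pairing with $\varphi_1$ gives
\begin{equation}\label{omega}
\omega=|E_1|-(F(Q),\varphi_1)/(Q,\varphi_1).
\end{equation}
We put $f=\nu Q^{2\mu}$, $L_-=H+\omega+f$ and $L_+=L_-+2\mu f$. The next lemma is standard, cf.\ \cite{KO}.

\begin{lemma}\label{ground}
Let $H$ have a negative eigenvalue. For each $\omega\ge0$ there is at most one ground state $Q_\omega$.
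\begin{itemize}
\item[i.] For $0<\omega<|E_1|$ it exists and is orbitally stable in $H^1$. The map $\omega\mapsto Q_\omega\in H^1$ is $C^1$ and $(Q_\omega,\partial_\omega Q_\omega)<0$. Both $Q_\omega$ and $\partial_\omega Q_\omega$ decay exponentially, locally uniformly in $\omega$.
\item[ii.] For $M>0$, the minimisers of $\cE$ on $\{\|\psi\|^2\le M\}$ are the functions $e^{i\theta}Q_\omega$, for one $\omega\in[0,|E_1|)$. If $\|Q_\omega\|^2<M$, then $\omega=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that two ground states satisfy $Q>\tilde Q$ on a maximal interval. There $Q'\tilde Q-Q\tilde Q'$ increases strictly from a nonnegative to a nonpositive value, which is absurd.

The functional $\cE+\omega\|\cdot\|^2$ on $H^1$, and $\cE$ on the $L^2$ ball, are coercive, weakly lower semicontinuous and negative on small multiples of $\varphi_1$. So they have nonzero minimisers. The modulus of a minimiser solves \eqref{gs} and is positive by uniqueness for the Cauchy problem. Hence the phase is constant. The modulus is unique by strict convexity in $|\psi|^2$. Minimising sequences of the first functional are precompact in $H^1$, which gives stability.

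Since $L_-Q=0$ and $Q>0$, we have $L_-\ge0$, so $L_+$ is positive and invertible for $\omega>0$. The implicit function theorem gives $\partial_\omega Q=-L_+^{-1}Q$. The decay follows from the comparison principle.
\end{proof}

We set $Q_{|E_1|}=0$, $\ell=a+1$ and $y=|x|-\ell$. If $v\in L^\infty_tH^1_{\rm loc}$ solves $i\partial_tv=-v''+g$ with $g\in L^\infty_tL^2_{\rm loc}$, then mollification in $x$ gives
\begin{equation}\label{mom}
\partial_t\Im(\bar vv')=-\big(2|v'|^2-\tfrac12(|v|^2)''+\Re\bar gv\big)'+2\Re\bar gv'.
\end{equation}
For a solution $u$ of \eqref{nls} put $\rho=|u|^2$, $j=\Im(\bar uu')$ and $P(\rho)=\frac{\mu\nu}{1+\mu}\rho^{1+\mu}$. On $|x|>a$,
\begin{equation}\label{cons}
\partial_t\rho+2j'=0,\qquad \partial_tj+S'=0,\qquad S=2|u'|^2-\tfrac12\rho''+P(\rho).
\end{equation}
On each of the two half-lines $y>0$ choose a weight $p(y)$ with $p(0)=0$ and $p'(0)=1$. Put $b=\int_0^yp$ and $\cI_p[v]=\int_{y>0}b\,\Im(\bar vv_y)\,dx$. Then \eqref{mom} gives
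\begin{equation}\label{vir}
\frac{d}{dt}\cI_p[v]=\int_{y>0}\Big(2p|v_y|^2-\tfrac12p''|v|^2+\Re\bar g(2bv_y+pv)\Big)dx-\tfrac12\sum_\pm|v(\pm\ell)|^2 .
\end{equation}
A term $c(t)v$ in $g$, with $c$ real, contributes zero. The term $F(v)$ contributes $\int pP(|v|^2)\ge0$.

\section{Main results}\label{main-res}

The main result describes all solutions of finite energy.

\begin{theorem}\label{global}
Assume {\rm(H1)} and {\rm(H2)}. There is $\mu_0>0$, depending only on $V$, with the following property. For $0<\mu<\mu_0$, every $\nu>0$ and every $\psi_0\in H^1(\R)$, there are $\omega_+\in[0,|E_1|]$ and a real function $\theta$ such that
\begin{equation}\label{conv}
\lim_{t\to\infty}\|\psi_t-e^{i\theta(t)}Q_{\omega_+}\|_p=0\qquad\text{for all }2<p\le\infty .
\end{equation}
\end{theorem}

Near a ground state no restriction on the power is needed.

\begin{theorem}\label{local}
Assume {\rm(H1)}, and let $\mu,\nu>0$ and $0<\omega_0<|E_1|$. If $\psi_0$ is sufficiently close to $Q_{\omega_0}$ in $H^1(\R)$, then \eqref{conv} holds with some $\omega_+$ close to $\omega_0$.
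\end{theorem}

\begin{remark}
Both theorems apply to $H_\alpha$ with $-1<a\alpha<0$. If $V$ and $\psi_0$ are even, the proofs use {\rm(H1)} and {\rm(H2)} only on even functions. So for even data both theorems hold for $H_\alpha$ with any $a>0$ and $\alpha<0$.
\end{remark}

\begin{remark}
By Lemma \ref{spec} below, under {\rm(H1)} the linearisation at $Q_\omega$, $0<\omega<|E_1|$, has no internal modes, no threshold resonances and no embedded eigenvalues. It has no unstable eigenvalues because $L_\pm\ge0$. For one $\delta$ its generalised kernel is two-dimensional \cite{MMS2}. This proves the defocusing case of \cite[Conjecture 1.1]{MMS2}.
\end{remark}

Now let $H=H_\alpha$ have two bound states and put $z_k(t)=(\psi_t,\varphi_k)$. The modes $(\varphi_1\pm\varphi_2)/\sqrt2$ represent the two wells, and their populations differ by $2\Re z_1\bar z_2$. Thus $2|z_1z_2|$ is the amplitude of the beating. For $\nu=0$ it is constant and can be as large as $|z_1|^2+|z_2|^2$.

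\begin{theorem}\label{beating}
Let $H=H_\alpha$ with $a\alpha<-1$, and let $\eps>0$. There is $\mu_0>0$ such that for $0<\mu<\mu_0$, every $\nu>0$ and every $\psi_0\in H^1(\R)$,
\[
\limsup_{T\to\infty}\frac1T\int_0^T\Big(|z_1z_2|-\eps\big(|z_1|^2+|z_2|^2\big)\Big)dt\le0 .
\]
\end{theorem}

\begin{remark}
The thresholds $\mu_0$ are not explicit, and we do not prove \eqref{conv} for general data in the cubic case. Theorem \ref{beating} does not assert convergence to a stationary state. The remainder in \eqref{conv} carries the radiated mass, so it need not tend to zero in $L^2$. We do not describe its profile.
\end{remark}

\section{Proofs of the main results}\label{proofs}

From now on we write $u(t,x)=\psi_t(x)$.

\subsection{Limit trajectories and a linear estimate}

The following proposition is proved in appendix \ref{app-ext}.

\begin{proposition}\label{ext}
Let $\mu,\nu>0$ and let $u$ solve \eqref{nls}. Then
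\begin{equation}\label{tail}
\lim_{R\to\infty}\limsup_{t\to\infty}\sup_{|x|\ge R}|u(t,x)|=0 .
\end{equation}
There is a smooth odd function $B$, equal to $0$ on $[-1,1]$ and to $1$ on $[9,\infty)$, such that for $R\ge\ell$ and $J_R(t)=\int B(x/R)j\,dx$,
\begin{gather}
\limsup_{t\to\infty}J_R(t)-\liminf_{t\to\infty}J_R(t)\le C_uR^{-2/\mu},\label{JR}\\
\limsup_{t_0\to\infty}\int_{t_0}^{t_0+1}\!\!\int_{4R\le|x|\le8R}\big(|u'|^2+R^{-2}|u|^2\big)\,dx\,dt\le C_uR^{1-2/\mu}.\label{box}
\end{gather}
\end{proposition}

By \eqref{tail} and the $H^1$ bound, $\{u(t)\}_{t\ge0}$ is precompact in the uniform norm. A locally uniform limit of solutions bounded in $H^1$ is a solution. By uniqueness, the flow is therefore continuous on the closure of this orbit. The set $\cK$ of uniform limit points of $u(t)$ as $t\to\infty$ is compact, connected and invariant.

Call a solution $U$ \emph{localised} if
\begin{equation}\label{loc}
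\sup_{t_0\in\R}\int_{t_0}^{t_0+1}\!\!\int(1+|x|)^{1/\mu}\big(|U'|^2+|U|^2\big)\,dx\,dt<\infty .
\end{equation}
If $\mu<1/3$, every solution with data in $\cK$ is localised. This follows from \eqref{box} by weak lower semicontinuity and summation over dyadic $R$.

For the linear estimate, fix $\gamma>0$ and put
\[
\|w\|_*^2=\|w\|_{H^1(-\ell-1,\ell+1)}^2+\int e^{-\gamma|x|}|w|^2dx,\qquad p_L(y)=\frac{y}{(1+y/L)^3}.
\]
Let $\cL=H+\omega_0+\cW$ act on $\C^n$-valued functions. Here $\omega_0\in\R$, and $\cW$ is the sum of a matrix potential and a finite rank operator, all built from bounded, exponentially decaying functions. Let $J$ be a diagonal matrix with entries $\pm1$. Let $l(w)$ be a finite vector of scalar products of $w$ with bounded, exponentially decaying functions.

\begin{lemma}\label{linear}
Suppose that for every $\tau\in\R$, the only $w\in H^1_{\rm loc}$ with
\begin{equation}\label{hyp}
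\cL w=\tau Jw,\qquad l(w)=0,\qquad\int|x||w'|^2dx<\infty
\end{equation}
is $w=0$. Then for every $\eta>0$ there are $L$ and $C$ such that, if $w\in L^\infty_tH^1$ solves $iJ\partial_tw=\cL w+g$ on a time interval and $\chi$ is a real $C^1$ function with compact support in that interval,
\begin{align*}
\int\chi^2\|w\|_*^2\,dt\le{}&\eta\int\chi^2\int_{y>0}p_L|w'|^2dx\,dt\\
&+C\int\Big(\chi^2\|g\|^2_{L^2(-L,L)}+\chi^2|l(w)|^2+\dot\chi^2\|w\|^2_{L^2(-L,L)}\Big)dt.
\end{align*}
\end{lemma}

The proof is in appendix \ref{app-lin}. Under (H2) the lemma applies to $\cL=H$, $J=1$ and $l(w)=((w,\varphi_k))_k$. Indeed, a solution of \eqref{hyp} vanishes for $|x|>a$ if $\tau>0$, is bounded if $\tau=0$, and lies in $H^1$ if $\tau<0$. In this case we take $\gamma=1$.

\subsection{Rigidity of localised solutions}\label{sec-rig}

The heart of the paper is the following statement.

\begin{proposition}\label{rigid}
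Assume {\rm(H1)} and {\rm(H2)}. If $\mu$ is small enough, depending only on $V$, every localised solution has the form $e^{i(\omega t+\theta)}Q_\omega$ with $0\le\omega\le|E_1|$.
\end{proposition}

Let $U\ne0$ be localised. Replacing $U$ by $U/\|U\|$ and $\nu$ by $\nu\|U\|^{2\mu}$, we may assume $\|U\|=1$. In this subsection $\mu$ is small, and constants are independent of $\mu$, $\nu$ and $U$.

Fix a real $\vartheta\in C_0^\infty(0,1)$ with $\int\vartheta^2=1$, and define the time average
\[
\av{h}=\lim_T\frac1T\int\vartheta(t/T)^2h(t)\,dt ,
\]
where the limit is taken along a fixed free ultrafilter on the positive integers. The average is linear and positive, and it vanishes on derivatives of bounded functions. It commutes with integration in $x$ for equicontinuous families with uniformly small tails. We put $\bar\rho(x)=\av{|U(\cdot,x)|^2}$.

\begin{lemma}\label{apriori}
For any $V$ we have $\nu\le C$ and $\sup_t\|U(t)\|_{H^1}\le C$. Moreover, for $|x|>a$ and for every interval $I\subset\{|x|>a\}$,
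\begin{equation}\label{KO}
\nu\bar\rho(x)^\mu\le\frac{1+\mu}{\mu^2(|x|-a)^2},\qquad\av{\int_I|U'|^2}\ge\frac{\nu}{1+\mu}\int_I\bar\rho^{1+\mu}.
\end{equation}
\end{lemma}

\begin{proof}
Consider $x>a$, and let $K$ be the measure $\av{|U'|^2}$. By \eqref{cons}, $\av S$ is a constant distribution. It vanishes, as one sees by translating a test function to infinity. Hence
\begin{equation}\label{stress}
\bar\rho''=4K+2\av{P(\rho)}.
\end{equation}
So $\bar\rho$ is convex and decreases to zero. Where $\bar\rho>0$, put $k=-\bar\rho'/(2\bar\rho)\ge0$ and $q=\nu\bar\rho^\mu/(1+\mu)$. The Cauchy--Schwarz and Jensen inequalities give $K\ge k^2\bar\rho$ and $\av{P(\rho)}\ge P(\bar\rho)$. Thus $k'\le-\mu q$. In particular $k$ is nonincreasing, so $\bar\rho$ is everywhere positive or identically zero on $x>a$.

Since $q'=-2\mu kq$, the function $k^2-q$ is nonincreasing. Its limit at infinity is nonnegative, so $k^2\ge q$. Therefore $K\ge q\bar\rho$ and $(q^{-1/2})'\ge\mu$. This proves \eqref{KO}.

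Let $m=\int_{|x|>a}\bar\rho\le1$. By convexity, the one-sided derivatives of $\bar\rho$ at $\pm\ell$ are $O(m)$. So \eqref{stress} gives
\begin{equation}\label{out}
\av{\int_{|x|>\ell}\big(|U'|^2+P(\rho)\big)}\lesssim m.
\end{equation}
Let $\phi$ solve $H\phi=-k_0^2\phi$ with $\phi=e^{-k_0x}$ for $x>a$. As $k_0\to\infty$, the Volterra equation gives $e^{k_0x}\phi=1+O(1/k_0)$ and $\phi'/\phi=-k_0+O(1)$. Fix $k_0$ so that $\phi>0$ and $\phi'/\phi\le-1$. The function $h=U/\phi$ solves
\[
i\partial_th=-h''-2(\phi'/\phi)h'+(\nu\rho^\mu-k_0^2)h\qquad\text{on }\R.
\]
Test \eqref{mom} for $h$ with a cutoff $\chi\ge0$, equal to $1$ on $[-\ell,\ell]$ and supported in $[-\ell-1,\ell+1]$, and average. The terms without derivatives of $\chi$ are
\[
\chi\big(-4(\phi'/\phi)|h'|^2+(\phi^{-2})'P(\rho)\big)\ge4\chi|h'|^2 .
\]
The others are $O(m)$ by \eqref{out}. Since also $\int_a^\ell\bar\rho\le m$, we get $1\le\av{\|U\|_{H^1}^2}\lesssim m\le1$.

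Suppose $\nu\ge2$. By \eqref{KO}, the integral of $\bar\rho$ over $|x|>a+2/\mu$ tends to zero with $\mu$. So its integral over $a<|x|<a+2/\mu$ is bounded below, and H\"older's inequality gives $\int_{|x|>a}\bar\rho^{1+\mu}\gtrsim\mu^\mu\gtrsim1$. The second inequality in \eqref{KO} now yields $\nu\lesssim1$. Finally $\cE[U]=\av{\cE[U]}\lesssim1$, which bounds $\|U(t)\|_{H^1}$ for all $t$.
\end{proof}

Write
\[
F(w)=\nu w+\mu\nu G(w),\qquad G(w)=w\,\frac{|w|^{2\mu}-1}{\mu}.
\]
On bounded sets, uniformly in $\mu$, we have $|\nabla G(w)|\lesssim1+|\log|w||$. So $G$ is uniformly H\"older continuous of any order below $1$. Distinguishing $|d|\le|\zeta|/2$ from $|d|>|\zeta|/2$, we also get
\begin{equation}\label{G}
|G(\zeta+d)-G(\zeta)|\lesssim|d|\,(1+|\log|\zeta||).
\end{equation}

Let $Q_\omega$ minimise $\cE$ on the unit ball of $L^2$. In this subsection we put $Q=Q_\omega/\|Q_\omega\|$, $\nu_0=\nu\|Q_\omega\|^{2\mu}\le\nu$ and $f=\nu Q^{2\mu}$. Then
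\begin{equation}\label{Q}
HQ+\omega Q+\nu_0Q^{1+2\mu}=0,\qquad\|Q\|=1,\qquad\omega=0\ \text{ if }\ \nu_0<\nu .
\end{equation}
On each half-line $y>0$ let $N=-Q_y/Q$, and define the virial weight by
\begin{equation}\label{weight}
p''=\mu fp,\qquad p(0)=0,\quad p'(0)=1,\qquad b=\int_0^yp .
\end{equation}

\begin{lemma}\label{profile}
We have $Q(\pm\ell)\sim\|Q\|_\infty\sim1$, $|Q'|\lesssim Q$ and $\|Q-\varphi_1\|\lesssim\mu$. Also $\nu\lesssim\nu_0$, and $\nu_0\gtrsim1$ if $\omega=0$. For $y>0$,
\begin{equation}\label{wb}
Q\lesssim(1+c\mu y)^{-1/\mu},\qquad y\le p\lesssim yQ^{-1/8},\qquad\mu fb^2\le p^2 ,
\end{equation}
and $p$ grows at most like $y^{C/\sqrt\mu}$. For every $\Lambda_0\ge1$ there is $y_1$ such that $bN\ge\Lambda_0p$ for $y\ge y_1$ and all sufficiently small $\mu$.
\end{lemma}

\begin{proof}
Since $(HQ,Q)<0$, $Q$ is bounded in $H^1$. The function $Q'/Q$ solves the Riccati equation $k'=V+O(1)-k^2$ on all of $\R$, so it is uniformly bounded. As $Q$ is convex for $|x|>a$, it follows that $Q(\pm\ell)\sim\|Q\|_\infty$.

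For $y>0$, the first integral of \eqref{Q} gives
\[
N^2=\omega+\frac{\nu_0Q^{2\mu}}{1+\mu},\qquad-\mu N^2\le N'\le0 .
\]
By \eqref{omega}, $\omega+\nu_0\|Q\|_\infty^{2\mu}\ge|E_1|$. Hence $N(0)\sim1$, and $\nu_0\gtrsim1$ if $\omega=0$. With Lemma \ref{apriori} this gives $\nu\lesssim\nu_0$, and so $f\lesssim N^2$. From $1/N\le1/N(0)+\mu y$ we get the decay of $Q$, and then $Q(\pm\ell)\sim1$ because $\|Q\|=1$.

Next, $(H+\omega+\nu_0)Q=-\mu\nu_0G(Q)=O(\mu)$ in $L^2$. Pairing with $\varphi_1$ gives $E_1+\omega+\nu_0=O(\mu)$. Thus $(H-E_1)Q=O(\mu)$ and $\|Q-\varphi_1\|\lesssim\mu$.

Clearly $p\ge y$. Since $f$ decreases, $p'^2=1+2\int_0^y\mu fpp'\ge\mu fp^2$. So $p(s)\le p'(s)/\sqrt{\mu f(y)}$ for $s\le y$, and integration gives $\mu fb^2\le p^2$. From $f'=-2\mu Nf$ and $f\lesssim N^2$ we get $f\lesssim(\mu y)^{-2}$. Hence $p''\le Cp/(\mu y^2)$, which gives the polynomial growth.

For fixed $\eps>0$ and small $\mu$, the function $\tilde p=yQ^{-\eps}$ satisfies $\tilde p''/\tilde p\ge(\eps^2-\eps\mu)N^2\ge\mu f$. By Sturm comparison, $p'/p\le1/y+\eps N$. With $\eps=1/8$ this completes \eqref{wb}. For $\Lambda=bN/p$ it gives
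\[
\Lambda'\ge N\Big(1-\Lambda\Big(2\mu+\eps+\frac1{yN(0)}\Big)\Big).
\]
Take $\eps=1/(8\Lambda_0)$ and $\mu\le1/(12\Lambda_0)$. Then $\Lambda'\ge N/2$ whenever $y\ge8\Lambda_0/N(0)$ and $\Lambda\le\Lambda_0$. Since $N\ge N(0)/2$ for $y\le12\Lambda_0/N(0)$, we have $\Lambda\ge\Lambda_0$ from that point on.
\end{proof}

By \eqref{wb}, for fixed $k,s>0$ the function $(1+|x|)^kQ^s$ is bounded uniformly in small $\mu$. Decompose
\[
U=zQ+d,\qquad z(t)=(U(t),Q),\qquad|z|^2+\|d\|^2=1 .
\]
We do not assume that $d$ is small. Put $\Delta=F(zQ+d)-F(zQ)$. The next lemma shows that the contribution of $\Delta$ to \eqref{vir} dominates the negative term coming from $p''$.

\begin{lemma}\label{key}
For all $t$,
\begin{multline*}
\int_{y>0}\Big(\Re\bar\Delta(2bd_y+pd)-\tfrac12p''|d|^2\Big)\\
\ge\int_{y>0}p\Big(\tfrac15\mu\nu|d|^{2+2\mu}-\tfrac12|d_y|^2\Big)-C\|d\|_*^2-C\mu^3\nu\|d\|^4 .
\end{multline*}
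\end{lemma}

\begin{proof}
Put $\zeta=zQ$, $s=|d|/|\zeta|\in[0,\infty]$ and $f_d=\nu(|\zeta|^2+|d|^2)^\mu$. Write $\Delta=f_dd+\Delta_1$. We claim that
\begin{equation}\label{D1}
|\Delta_1|\lesssim\mu f_d|d|(1+s)^{-1/2}.
\end{equation}
If $\zeta=0$, then $\Delta_1=0$. Otherwise we may take $\zeta=\nu=1$ by homogeneity. With $r=|1+d|^2/(1+s^2)\in[0,2]$,
\[
\Delta_1=f_d(1+d)(r^\mu-1)+(f_d-1).
\]
We have $\sqrt r\,|r^\mu-1|\le2\mu\sqrt r\,|\log r|\le2\mu|r-1|\le4\mu s/(1+s^2)$, and $f_d-1\le\mu f_d\log(1+s^2)$. This proves \eqref{D1}.

Define
\[
\Psi=2|\zeta|^2\big(f_d-\nu|\zeta|^{2\mu}\big),\qquad\Phi=\frac{\nu}{1+\mu}\Big((|\zeta|^2+|d|^2)^{1+\mu}-|\zeta|^{2+2\mu}\Big).
\]
Then $(1+\mu)\Phi=f_d|d|^2+\Psi/2$ and $\partial_y\Phi=f_d\,\partial_y|d|^2-N\Psi$. Integration by parts gives
\[
\int\Re f_d\bar d\,(2bd_y+pd)=\int\big(\mu p\Phi+(bN-p/2)\Psi\big).
\]
Since $\Psi=2|\zeta|^2f_d(1-(1+s^2)^{-\mu})$, we have
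\[
\frac{2\mu f_d|d|^2}{1+s^2}\le\Psi\le2\mu f_d|d|^2 .
\]
Put $e=\mu pf_d|d|^2$. For $z\neq0$ we have $f_d\le f(1+s^2)^\mu\le f(1+s)^{1/2}$. By \eqref{D1} and $\mu fb^2\le p^2$,
\[
|\Delta_1|(2b|d_y|+p|d|)\le\tfrac12p|d_y|^2+\frac{2b^2}{p}|\Delta_1|^2+p|\Delta_1||d|\le\tfrac12p|d_y|^2+\frac{C_0\,e}{(1+s)^{1/2}},
\]
with an absolute constant $C_0$. Choose $\Lambda_0\ge1$ so that
\[
\frac9{10}+\frac{2\Lambda_0-1}{1+s^2}-\frac{C_0}{(1+s)^{1/2}}\ge\frac34\qquad\text{for all }s,
\]
and take $y_1$ from Lemma \ref{profile}. For $y\ge y_1$ the density contributed by $\Delta$ is at least $\frac34e-\frac12p|d_y|^2$. For $y\le y_1$ the same holds up to an error $Ce\lesssim|d|^2$, whose integral is $O(\|d\|_*^2)$.

It remains to bound $\frac12p''|d|^2=\frac12\mu fp|d|^2$. If $|z|\ge1/2$ or $|d|\ge\mu Q$, then $f_d\ge\mu^{2\mu}f$, so this term is at most $\frac{11}{20}e$ for small $\mu$. Otherwise $\|d\|^2\ge3/4$ and the term is at most $\mu^3fpQ^2\|d\|^4$, whose integral is $O(\mu^3\nu\|d\|^4)$. Since $e\ge\mu\nu p|d|^{2+2\mu}$, the lemma follows.
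\end{proof}

The integrals above converge whenever $(1+|x|)^{1/(2\mu)}d(t)\in H^1$, and the lemma is used only at such times. By \eqref{loc} and \eqref{wb} this is the case for almost every $t$.

\begin{proof}[Proof of Proposition \ref{rigid}]
\emph{Step 1: the equation for $d$.} By \eqref{Q},
\[
i\partial_td=Hd+\Delta+g,\qquad g=\mu\sigma G(Q)+\varkappa(t)Q,\qquad\sigma=(\nu|z|^{2\mu}-\nu_0)z .
\]
The relation $(d,Q)=0$ gives
\[
\varkappa=\mu\nu_0(d,G(Q))-(\Delta-\nu d,Q)-\mu\sigma(G(Q),Q).
\]
We have $|\sigma|\le\nu-\nu_0+\nu\|d\|^2$. Using \eqref{G} if $|z|\ge1/2$, and $\|d\|^2\ge3/4$ otherwise, we find
\begin{equation}\label{src}
|\Delta-\nu d|\lesssim\mu\nu\big(|d|(1+|\log Q|)+\|d\|^2\big),\qquad|g|\lesssim\mu\Gamma Q^{1/2},
\end{equation}
where $\Gamma(t)=\nu-\nu_0+\nu\|d\|^2+\int Q^{1/2}|d|$. Put
\[
\cA=\av{\|d\|_*^2},\qquad\cD=\av{\int_{y>0}p|d_y|^2},\qquad\cB=\mu\nu\av{\|d\|^{2+2\mu}}.
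\]
Since $p\ge y$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{log}
\av{|d(\cdot,x)|^2}\lesssim(\cA+\cD)\log(2+|x|).
\end{equation}
As $\|d\|\le1$ and $\nu\lesssim1$, it follows that
\begin{equation}\label{Gam}
\mu^2\av{\Gamma^2}\lesssim\mu^2(\nu-\nu_0)^2+\mu(\cA+\cB+\cD).
\end{equation}

\emph{Step 2: the exterior estimate.} We average \eqref{vir} for $d$ with the weight \eqref{weight}. The left side has average zero. To see this, cut $b$ off at $y\sim Y$, average, and let $Y\to\infty$. The errors vanish by \eqref{loc}, because $p$ grows at most like $y^{C/\sqrt\mu}$.

By \eqref{wb}, \eqref{src} and \eqref{log}, the source $g$ contributes at most
\[
\tfrac12\cD+C\mu^2\av{\Gamma^2}+C\mu\av{\Gamma^2}^{1/2}(\cA+\cD)^{1/2}.
\]
Since $\int_1^\infty y^{-1/\mu}dy\le1$, H\"older's inequality gives $\|d\|^{2+2\mu}\lesssim\|d\|_*^2+\int_{y>1}y|d|^{2+2\mu}$. Lemma \ref{key} and \eqref{Gam} therefore yield, for small $\mu$,
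\begin{equation}\label{step2}
\cB+\cD\le C_1\big(\cA+\mu^2(\nu-\nu_0)^2\big).
\end{equation}

\emph{Step 3: the interior estimate.} Apply Lemma \ref{linear} to $e^{i\nu t}d$, with $\cL=H$, $\eta=1/(2C_1)$ and $\chi=\vartheta(\cdot/T)$. By \eqref{src}, the source $\Delta-\nu d+g$ is $O(\mu(|d|+\Gamma))$ on $(-L,L)$. Also $(d,\varphi_1)=(d,\varphi_1-Q)$. By \eqref{log} and Lemma \ref{profile}, its mean square is $o(1)(\cA+\cD)$ as $\mu\to0$. Since $p_L\le p$,
\[
\cA\le\frac{\cD}{2C_1}+C\mu^2(\nu-\nu_0)^2+o(1)(\cA+\cB+\cD).
\]
Together with \eqref{step2} this gives
\begin{equation}\label{step3}
\cA+\cB+\cD\lesssim\mu^2(\nu-\nu_0)^2 .
\end{equation}

\emph{Step 4: there is no excess of mass.} Suppose $\epsilon=\nu-\nu_0>0$. Then $\omega=0$ and $\nu\sim1$. By \eqref{step3} and Jensen's inequality, $\av{\|d\|^2}\lesssim(\mu\epsilon^2)^{1/(1+\mu)}\lesssim\sqrt\mu\,\epsilon$. Hence on $I=(\ell,\ell+1)$ we have $\bar\rho=Q^2+O(\sqrt\mu\,\epsilon)$ and
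\[
\av{\int_I|U'|^2}=\int_IQ'^2+O(\sqrt\mu\,\epsilon)=\frac{\nu_0}{1+\mu}\int_IQ^{2+2\mu}+O(\sqrt\mu\,\epsilon).
\]
The second inequality in \eqref{KO} now gives $\epsilon\lesssim\sqrt\mu\,\epsilon$, which is impossible for small $\mu$.

Thus $\nu_0=\nu$ and $\cA=\cB=\cD=0$. So $\inf_t\|d(t)\|_{H^1}=0$, and conservation of energy gives $\cE[U(t)]=\cE[Q]$ for all $t$. By Lemma \ref{ground}, $U(t)=e^{i\theta(t)}Q$, and the equation gives $\dot\theta=\omega$.
\end{proof}

\subsection{Solutions near a ground state}

In this subsection we assume (H1). The numbers $\mu,\nu>0$ are arbitrary, and constants may depend on them. For ground states of translation invariant equations, the absence of embedded eigenvalues was proved in \cite{CGP}.

\begin{lemma}\label{spec}
Let $Q=Q_\omega$ with $0<\omega<|E_1|$, and let $\tau\in\R$, $c\in\C$. Suppose that $\xi,\zeta\in H^1_{\rm loc}$ satisfy $\int|x|(|\xi'|^2+|\zeta'|^2)<\infty$ and
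\[
L_+\xi=\tau\zeta+cQ,\qquad L_-\zeta=\tau\xi,\qquad(\xi,Q)=(\zeta,Q)=0 .
\]
Then $\xi=\zeta=0$.
\end{lemma}

\begin{proof}
We may take $\xi,\zeta,c$ real and $\tau\ge0$. The functions $\eta_\pm=\xi\pm\zeta$ solve
\begin{equation}\label{eta}
(L_-\mp\tau)\eta_\pm+2\mu f\xi=cQ .
\end{equation}
The term $cQ$ can be removed by adding $cQ/\tau$ to $\zeta$ or, if $\tau=0$, $c\,\partial_\omega Q$ to $\xi$. Since $f$ decays exponentially, the homogeneous system has at each end a fundamental system asymptotic to that of $\eta_\pm''=(\omega\mp\tau)\eta_\pm$, see \cite[Chap.~3]{CL}. The integrability assumption excludes the growing and the oscillating solutions.

Let $\tau\le\omega$. Then $\eta_\pm$ decay exponentially, except that for $\tau=\omega$ the function $\eta_+$ tends to constants with exponentially decaying derivative. Pair \eqref{eta} with $\eta_\pm$ and add:
\[
((L_--\tau)\eta_+,\eta_+)+((L_-+\tau)\eta_-,\eta_-)+4\mu\int f\xi^2=0 .
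\]
By (H1) and $f>0$, the only negative eigenvalue of $H+f$ is $-\omega$. Hence $L_-\ge\omega$ on $Q^\perp$, and all three terms are nonnegative. For $\tau=\omega$ one sees this for the first term by cutting $\eta_+$ off at a large distance and subtracting a small multiple of $Q$. Therefore $\xi=\eta_-=0$.

Let $\tau>\omega$ and $\zeta_0=\zeta+cQ/\tau$. If $(\xi,\zeta_0)\neq0$, then after multiplication by a constant,
\[
(\xi,\zeta_0)=e^{-\sqrt{\omega+\tau}\,x}\big((1,-1)+o(1)\big),\qquad x\to+\infty .
\]
The functions $X=\xi/Q$ and $Y=-\zeta_0/Q$ are positive near $+\infty$ and satisfy, on all of $\R$,
\[
Q^2X'=-\int_x^\infty Q^2(2\mu fX+\tau Y),\qquad Q^2Y'=-\tau\int_x^\infty Q^2X .
\]
So they increase as $x$ decreases, and they stay positive on $\R$. This contradicts $(\xi,Q)=0$. Hence $\xi=\zeta_0=0$, and $(\zeta,Q)=0$ gives $\zeta=0$.
\end{proof}

Fix $\omega_0\in(0,|E_1|)$ and put $\operatorname{dist}(u)=\inf_\theta\|u-e^{i\theta}Q_{\omega_0}\|_\infty$. Since $(Q_\omega,\partial_\omega Q_\omega)\ne0$, the implicit function theorem gives, for small $\operatorname{dist}(u)$, a locally unique decomposition
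\begin{equation}\label{mod}
u=e^{i\theta}(Q_\omega+w),\qquad(w,Q_\omega)=0 .
\end{equation}
It is Lipschitz in the uniform norm, and along a solution $\theta$ and $\omega$ are $C^1$ in $t$. The next estimate requires smallness of $w$ only in $L^\infty$, so it tolerates radiation of any mass and energy.

\begin{proposition}\label{near}
There are $\eps,\gamma,L,C>0$ such that, if $u$ solves \eqref{nls} and $\operatorname{dist}(u(t))\le\eps$ on a time interval $I$, then
\begin{equation}\label{near:eq}
\int_I\Big(|\dot\omega|+\int e^{-\gamma|x|}|w|^2dx\Big)dt\le C\Big(\operatorname*{osc}_I\cI_{p_L}[w]+\sup_I\|w\|_\infty^2\Big).
\end{equation}
\end{proposition}

\begin{proof}
Write $Q=Q_{\omega(t)}$ and $\Delta=F(Q+w)-F(Q)$. Choose $\gamma$ so that $Q^{\min(1,2\mu)}+|\partial_\omega Q|\lesssim e^{-2\gamma|x|}$ for $\omega$ near $\omega_0$. We have
\[
i\partial_tw=(H+\dot\theta)w+\Delta+(\dot\theta-\omega)Q-i\dot\omega\,\partial_\omega Q .
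\]
Pairing with $Q$ and using \eqref{mod},
\begin{align*}
(\dot\theta-\omega)\|Q\|^2-i\dot\omega(Q-w,\partial_\omega Q)&=-(\Delta-fw,Q)\\
&=-2\mu(f\Re w,Q)+O\Big(\int e^{-\gamma|x|}|w|^2\Big).
\end{align*}
The last step follows by distinguishing $|w|\le Q/2$ from $|w|>Q/2$. Hence
\begin{equation}\label{par}
|\dot\omega|+\Big|\dot\theta-\omega+2\mu\frac{(f\Re w,Q)}{\|Q\|^2}\Big|\lesssim\int e^{-\gamma|x|}|w|^2 .
\end{equation}
The same distinction gives $|\Delta-F(w)|\lesssim Q^{\min(1,2\mu)}|w|$. So $i\partial_tw=(H+\dot\theta)w+F(w)+g_1$ with $|g_1|\lesssim e^{-2\gamma|x|}(|w|+\|w\|_*)$. An integration by parts shows that
\[
\int_0^\infty p_L\Big|w_y-\frac{2w}{L+y}\Big|^2dy=\int_0^\infty\Big(p_L|w_y|^2-\frac13p_L''|w|^2\Big)dy .
\]
The primitive $b_L=\frac12y^2(1+y/L)^{-2}$ of $p_L$ is bounded, and $b_L^2/p_L\le y^3$. Thus \eqref{vir} gives
\begin{equation}\label{vir2}
\frac d{dt}\cI_{p_L}[w]\ge\frac14\int_{y>0}p_L|w'|^2-C_2\|w\|_*^2,
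\end{equation}
with $C_2$ independent of $L$.

For $W=(W_1,W_2)$ let $J=\operatorname{diag}(1,-1)$ and, with all coefficients taken at $\omega_0$,
\[
(\cL W)_k=L_-W_k+\mu f(W_1+W_2)-\mu\frac{(f(W_1+W_2),Q)}{\|Q\|^2}Q,\qquad l(W)=\big((W_k,Q)\big)_{k=1,2}.
\]
The equation $\cL W=\tau JW$ has the form \eqref{eta}. By Lemma \ref{spec} we may apply Lemma \ref{linear} with $\eta=1/(16C_2)$. This fixes $L$.

By \eqref{par} and $F\in C^1$, the vector $W=(w,\bar w)$ solves $iJ\partial_tW=\cL W+g$ with $\|g\|_{L^2(-L,L)}+|l(W)|=o(1)\|w\|_*$ as $\eps\to0$. For small $\eps$, Lemma \ref{linear} and \eqref{vir2} give
\[
\int\chi^2\|w\|_*^2\,dt\lesssim\Big|\int\chi^2\frac d{dt}\cI_{p_L}[w]\,dt\Big|+\int\dot\chi^2\|w\|_\infty^2\,dt .
\]
It suffices to treat bounded $I$, and \eqref{near:eq} follows from \eqref{par} alone if $|I|\le2$. Otherwise take $\chi=1$ except on the first and last unit intervals of $I$, and integrate by parts in $t$. With \eqref{par} this proves \eqref{near:eq}.
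\end{proof}

\subsection{Proofs of Theorems \ref{global} and \ref{local}}

\begin{proof}[Proof of Theorem \ref{global}]
By Proposition \ref{rigid}, the limit set $\cK$ consists of functions $e^{i\theta}Q_\omega$. If none of them has $0<\omega<|E_1|$, then by connectedness $\cK$ is $\{0\}$ or lies in the orbit of $Q_0$. This gives \eqref{conv} for $p=\infty$.

Otherwise there are $\omega_0\in(0,|E_1|)$ and $t_n\to\infty$ with $\operatorname{dist}(u(t_n))\to0$. Let $I_n$ be the maximal interval starting at $t_n$ on which $\operatorname{dist}(u(t))\le\eps$. The distance from $u(t)$ to $\cK$ tends to zero. By \eqref{omega}, a ground state uniformly close to $Q_{\omega_0}$ has frequency close to $\omega_0$, so its decomposition \eqref{mod} has $w=0$. For small $\eps$ it follows that $\sup_{I_n}\|w\|_\infty\to0$.

Since $b_L-L^2/2\in L^2(0,\infty)$ and $w$ is bounded in $H^1$, we have for each fixed $R$
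\[
\cI_{p_L}[w]=\frac{L^2}2\int B(x/R)\Im(\bar ww')\,dx+O_R(\|w\|_\infty)=\frac{L^2}2J_R+O_R(\|w\|_\infty).
\]
In the second step the term containing $Qw'$ is integrated by parts. Letting $n\to\infty$ and then $R\to\infty$, we see from \eqref{JR} that the oscillation of $\cI_{p_L}[w]$ on $I_n$ tends to zero.

Now \eqref{near:eq} gives $\sup_{I_n}|\omega-\omega_0|\to0$, and so $\sup_{I_n}\operatorname{dist}(u(t))\to0$. Hence $I_n=[t_n,\infty)$ for large $n$, and \eqref{conv} holds for $p=\infty$ with $\omega_+=\omega_0$. The other values of $p$ follow by interpolation with the $L^2$ bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
By orbital stability, Proposition \ref{near} applies on $[0,\infty)$, and $\cI_{p_L}[w]$ is bounded. So $\omega(t)$ converges. The function $t\mapsto\int e^{-\gamma|x|}|w|^2dx$ is integrable and uniformly continuous, hence tends to zero. With the $H^1$ bound and \eqref{tail} this gives $\|w(t)\|_\infty\to0$.
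\end{proof}

\subsection{Proof of Theorem \ref{beating}}

The mechanism is the nonlinear Fermi golden rule \cite{Si,SW}. We need not assume that it holds: a superposition of the two modes has zeros, and at these zeros the nonlinearity generates arbitrarily high harmonics.

Let $G_0(w)=w\log|w|^2$. For $z\in\C^2$ put $\xi=z_1\varphi_1+z_2\varphi_2$ and expand
\[
G_0(e^{-itH}\xi)=\sum_{n\in\mathbb Z}G_n(x;z)e^{-i\tau_nt},\qquad\tau_n=E_1+n(E_2-E_1).
\]
For $\tau=k^2>0$, the even solution of $He=\tau e$ is
\[
e(x,\tau)=\cos kx+\frac\alpha k\cos(ka)\,\sin\big(k\max(|x|-a,0)\big).
\]
For $\tau_n>0$ put $B_n(z)=\int G_n(x;z)e(x,\tau_n)\,dx$. These functions are continuous in $z$.

\begin{lemma}\label{fgr}
If $z_1z_2\ne0$, then $B_n(z)\ne0$ for infinitely many $n$.
\end{lemma}

\begin{proof}
After a time translation and a phase rotation we may assume $z_1,z_2>0$, with $\varphi_2>0$ on $x>0$. Put $s(x)=z_2\varphi_2/(z_1\varphi_1)$. For $x\ge0$,
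\[
\varphi_2'\varphi_1-\varphi_2\varphi_1'=(E_2-E_1)\int_x^\infty\varphi_1\varphi_2>0 .
\]
So $s$ is odd and $C^1$, with $s'>0$. As $E_1<E_2$, it tends to infinity with $x$. Let $s(x_*)=1$.

The Fourier series of $\log|1+se^{i\phi}|^2$ shows that $G_n=z_1\varphi_1c_n(s)$ for even $n\ge2$, where
\[
n(n-1)\,c_n(s)=\begin{cases}s^n,&|s|\le1,\\ s^{-n}\big(1+n(s^2-1)\big),&|s|\ge1.\end{cases}
\]
Thus $G_n$ is even and nonnegative. Since $s'(x_*)>0$, we have $\int_0^\infty G_n\gtrsim n^{-3}$ and $\int_0^\infty|x-x_*|G_n\lesssim n^{-4}$. With $k_n=\sqrt{\tau_n}\sim\sqrt n$ it follows that
\[
B_n(z)=2\big(\cos(k_nx_*)+O(n^{-1/2})\big)\int_0^\infty G_n\,dx.
\]
Since $k_n\to\infty$ and $k_{n+2}-k_n\to0$, we have $\cos(k_nx_*)\ge1/2$ for infinitely many even $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{beating}]
Suppose that the upper limit is positive. The Krylov--Bogolyubov construction gives an invariant probability measure on $\cK$ for which the integrand has positive mean. By Birkhoff's theorem, the integrand then has positive time average along some localised solution $U$. We normalise $\|U\|=1$ as in section \ref{sec-rig}. It suffices to prove that
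\begin{equation}\label{goal}
\av{|z_1|^2+|z_2|^2}=1-o(1),\qquad\av{|z_1z_2|}=o(1)
\end{equation}
as $\mu\to0$, uniformly in $\nu$ and $U$.

By Lemma \ref{apriori}, $\delta=\mu\nu\lesssim\mu$. The function $u=e^{i\nu t}U$ is uniformly bounded and solves $i\partial_tu=Hu+\delta G(u)$. Write $u=\xi+v$ with $\xi=z_1\varphi_1+z_2\varphi_2$ and $v\perp\varphi_1,\varphi_2$. By the H\"older continuity of $G$,
\[
i\dot z_k=E_kz_k+O(\delta),\qquad i\partial_tv=Hv+F(v)-\nu v+O(\delta e^{-c|x|}).
\]
Average \eqref{vir} with $p=y$, and use the analogue of \eqref{log}. This gives
\[
\av{\int_{y>0}y\big(|v'|^2+\delta|v|^{2+2\mu}\big)}\lesssim\av{\|v\|_*^2}+\delta^2 .
\]
Lemma \ref{linear} gives $\av{\|v\|_*^2}\le\eta\av{\int_{y>0}y|v'|^2}+C_\eta\delta^2$. So both sides above are $O(\delta^2)$. Hence $h(x)=\av{|v(\cdot,x)|^2}^{1/2}$ satisfies $\int(1+|x|)h^{2+2\mu}\lesssim\delta$. By H\"older's inequality $\int h^2=o(1)$, which is the first part of \eqref{goal}.

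We also need
\begin{equation}\label{h}
\int h^{9/10}dx=o(1).
\end{equation}
Put $q=\frac{10}9(2+2\mu)$, so that $2.2<q<2.4$. By H\"older's inequality the integral over $|x|\le\delta^{-2}$ is $O(\delta^{(5-2q)/q})$. For $|x|\ge\delta^{-2}$, \eqref{KO} gives $\bar\rho^\mu\lesssim(\delta x)^{-2}\le1/|x|$, and $h\le\bar\rho^{1/2}+Ce^{-c|x|}$. This proves \eqref{h}.

Fix $n$ with $\tau_n>0$. Choose $\beta\in C_0^\infty(0,\infty)$ equal to $1$ at $\tau_n$ and vanishing at the other $\tau_m$. Define
\[
(\cR g)(t)=\iint k(s,x)g(t-s,x)\,ds\,dx,\qquad k(s,x)=\frac1{2\pi}\int\beta(\tau)e(x,\tau)e^{-i\tau s}d\tau .
\]
Then $\int(1+|s|)|k(s,x)|\,ds\lesssim(1+|x|)^3$. By Plancherel's theorem, $\|\cR g\|_{L^2_t}\lesssim\int\|g(\cdot,x)\|_{L^2_t}dx$.

Let $\vartheta_T=\vartheta(\cdot/T)$. Since $He=\tau e$ and $u$ is localised, $\cR(i\partial_t-H)(\vartheta_Tu)=0$. Therefore
\[
\delta\|\cR(\vartheta_TG(u))\|_{L^2_t}=\|\cR(\dot\vartheta_Tu)\|_{L^2_t}\to0\qquad(T\to\infty).
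\]
Using $|G(u)-G(\xi)|\lesssim|v|^{9/10}$ and \eqref{h}, we obtain
\[
\av{|\cR G(\xi)|^2}=\lim_TT^{-1}\|\cR(\vartheta_TG(\xi))\|^2_{L^2_t}=o(1).
\]
We have $\xi(t-s)=e^{isH}\xi(t)+O(\delta|s|e^{-c|x|})$, and $|G(w)-G_0(w)|\lesssim\mu|w|^{1/2}$ on bounded sets. So $(\cR G(\xi))(t)=B_n(z(t))+o(1)$ uniformly in $t$. Thus $\av{|B_n(z)|^2}=o(1)$ for each $n$.

By Lemma \ref{fgr} and compactness, for every $\eps'>0$ there are $n_0$ and $C$ such that
\[
|z_1z_2|\le\eps'+C\sum_{n\le n_0,\ \tau_n>0}|B_n(z)|^2\qquad\text{for }|z|\le1 .
\]
Averaging gives the second part of \eqref{goal}.
\end{proof}

\appendix

\section{Proof of Proposition \ref{ext}}\label{app-ext}

We work on $x>0$; the other half-line is symmetric. Constants may depend on $u$, $\mu$ and $\nu$. Take $h_0\in C_0^\infty(1,9)$ with $0\le h_0\le1$ and $h_0=1$ on $[2,8]$. Put $h=h_0^n$ with an integer $n\ge2+2/\mu$, so that $|h''|^{1+1/\mu}\lesssim h^{1/\mu}$. Let $B_0(s)=\int_0^sh$, and let $B$ be the odd extension of $B_0/B_0(9)$.

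\emph{The momentum.} Let $R(t)\ge\ell$ be locally Lipschitz with $|\dot R|\le1/R$, and put $I(t)=\int B_0(x/R)j\,dx$. By \eqref{cons}, with $h$ evaluated at $x/R$,
\[
\dot I=\frac1R\int\Big(h\,(2|u'|^2+P)-\frac{h''\rho}{2R^2}-\dot R\,\frac xR\,hj\Big)dx .
\]
The last term in the bracket is at most $h|u'|^2+21R^{-2}h\rho$ in modulus. By Young's inequality, $R^{-2}(22h+|h''|)\rho\le\frac12hP+CR^{-2-2/\mu}$. Hence
\begin{equation}\label{one}
\dot I\ge D-CR^{-2-2/\mu},\qquad D=\frac1R\int_{2R}^{8R}\Big(|u'|^2+\frac{\rho}{R^2}+\frac P2\Big)dx .
\end{equation}

\emph{The interaction functional.} Let $\chi=\chi_0(x/R)$, where $\chi_0$ is smooth, equal to $0$ on $(-\infty,2]$ and to $1$ on $[8,\infty)$. Put $m=-\int_x^\infty\chi\rho$ and $M(t)=\int m\chi j\,dx$. We have $\partial_tm=-2\chi j-\int_x^\infty q$ with $q=\rho\,\partial_t\chi+2\chi'j$, and $\rho S-2j^2=\frac12\rho'^2-\frac12\rho\rho''+\rho P$. Therefore
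\begin{align*}
\dot M={}&\int\chi^2(\rho'^2+\rho P)-\int\chi j\int_x^\infty q+\frac32\int\chi\chi'\rho\rho'\\
&+\int m\Big(j\,\partial_t\chi+\chi'(2|u'|^2+P)+\frac12\chi''\rho'\Big).
\end{align*}
All integrands but the first are supported in the layer $[2R,8R]$. Put $X=(RD)^{1/2}$. On the layer,
\[
\|u\|_{L^2}\lesssim\min(1,RX),\qquad\|u\|_{L^\infty}^2\lesssim X,\qquad\int|u||u'|\lesssim\min(X,RX^2).
\]
Also $|\chi'|\lesssim R^{-1}$ and $|\chi''|+|\partial_t\chi|\lesssim R^{-2}$, so $\int|q|\lesssim X/R$. Each error term is thus $O(D)$. For a large constant $A$, the functional $Z=M+AI$ satisfies
\begin{equation}\label{two}
\dot Z\ge D+\int_{8R}^\infty\rho P\,dx-CR^{-2-2/\mu}.
\end{equation}

\emph{The choice of $R(t)$.} The functionals $I$ and $Z$ are bounded. For $R=\sqrt t$ the error in \eqref{one} and \eqref{two} is integrable, so along this curve both converge as $t\to\infty$. Now fix $R_0\ge\ell$ and, for large $t_0$, take
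\[
R(t)=\min\big(t,\ R_0^2+2|t-t_0|\big)^{1/2},\qquad t_0/2\le t\le2t_0 .
\]
This curve satisfies $|\dot R|\le1/R$ and $R(t_0)=R_0$, and it equals $\sqrt t$ at both ends. Moreover $\int R^{-2-2/\mu}dt\lesssim R_0^{-2/\mu}+o(1)$ as $t_0\to\infty$.

Integrating \eqref{one} over $[t_0/2,t_0]$ and over $[t_0,2t_0]$ shows that $I(t_0)$ is within $CR_0^{-2/\mu}+o(1)$ of the limit of $I$ along $\sqrt t$. This proves \eqref{JR}. Integrating \eqref{two} over the whole interval gives
\[
\limsup_{t_0\to\infty}\int_{t_0}^{t_0+1}\Big(D+\int_{8R}^\infty\rho P\,dx\Big)dt\lesssim R_0^{-2/\mu}.
\]
On $[t_0,t_0+1]$ we have $R_0\le R\le2R_0$. The first term gives \eqref{box}. The second gives \eqref{tail}, because $u$ is uniformly continuous in $(t,x)$. \qed

\section{Proof of Lemma \ref{linear}}\label{app-lin}

Apply Plancherel's theorem in $t$ to $\chi w$. It then suffices to find $L$ and $C$ such that
\[
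\|w\|_*^2\le\eta\int_{y>0}p_L|w'|^2+C\|(\cL-\tau J)w\|_{L^2(-L,L)}^2+C|l(w)|^2
\]
for all $\tau\in\R$ and $w\in H^1$. Suppose that this fails for $L=C=n$, with $\tau=\tau_n$, $w=w_n$ and $\|w_n\|_*=1$. Then
\[
\int_{y>0}p_n|w_n'|^2\le1/\eta,\qquad l(w_n)\to0,\qquad(\cL-\tau_nJ)w_n\to0\ \text{ in }L^2_{\rm loc}.
\]
Since $p_n\ge p_1$, the sequence is bounded in $H^1_{\rm loc}$ and $|w_n(x)|\lesssim(1+|x|)^{3/2}$. Along a subsequence, $w_n\to w$ locally uniformly, with $\int_{y>0}y|w'|^2\le1/\eta$. By dominated convergence $l(w)=0$, $\cW w_n\to\cW w$ in $L^2_{\rm loc}$, and $\int e^{-\gamma|x|}|w_n-w|^2\to0$.

Suppose first that $\tau_n\to\tau\in\R$. Then $w$ satisfies \eqref{hyp}, so $w=0$. By the equation, $w_n'$ is bounded in $BV_{\rm loc}$. Hence $w_n\to0$ in $H^1_{\rm loc}$, contradicting $\|w_n\|_*=1$.

Suppose next that $|\tau_n|\to\infty$. Dividing the equation by $\tau_n$ gives $w=0$. Each component $v_n$ of $w_n$ solves $(H-s_n)v_n=g_n$, with $s_n=\pm\tau_n$ and $g_n\to0$ in $L^2_{\rm loc}$. Testing with $\phi^2v_n$, for real $\phi\in C_0^\infty(\R)$, gives
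\begin{equation}\label{equi}
\int\phi^2\big(|v_n'|^2-s_n|v_n|^2\big)\to0 .
\end{equation}
If $s_n\to-\infty$, this shows that $v_n'\to0$ in $L^2_{\rm loc}$.

If $s_n\to+\infty$, put $e_n=(|v_n'|^2+s_n|v_n|^2)^{1/2}$. It is bounded in $L^2_{\rm loc}$ by \eqref{equi}. Its variation on a compact interval is at most $\int|v_n|\,d|V|+\int|g_n|$, which tends to zero. So along a subsequence $e_n$ converges locally uniformly to a constant $e$. By \eqref{equi}, $\int\phi^2|v_n'|^2\to\frac12e^2\int\phi^2$. The bound on $\int p_n|w_n'|^2$ forces $e=0$.

In both cases $w_n'\to0$ in $L^2_{\rm loc}$, which again contradicts $\|w_n\|_*=1$. \qed

\end{document}
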